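\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)}}

\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\MK}{\mathbb M_{K}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\bd}{\partial}
\newcommand{\Wh}{[\iota_l,\iota_l]}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\inn}{int}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{Free involutions on Kervaire manifolds}
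\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kervaire manifold $\MK^{4k+2}$ admits a free, orientation-preserving piecewise linear (PL) involution if and only if $k=2^j-1$. This answers a question of Crowley and Hambleton, who constructed such involutions up to dimension $126$. More generally, for a group $\pi$ of odd order, $\bZ/2\times\pi$ acts freely on $\MK^{4k+2}$ if and only if $k=2^j-1$ and $\pi$ is abelian of rank at most two. In place of elements of Kervaire invariant one, the construction uses the stable maps underlying Mahowald's family $\eta_j$.
\end{abstract}

\maketitle

\section{Introduction}

Kervaire's example \cite{Kervaire} of a PL manifold with no smooth structure belongs to a family with one member in each dimension $4k+2$. To form the \emph{Kervaire manifold} $\MK^{4k+2}$, one plumbs together two tangent disc bundles of $S^{2k+1}$ and adds the cone on the boundary. The result is a closed PL manifold which is parallelizable away from the cone point and has the cohomology ring of $S^{2k+1}\times S^{2k+1}$. For $k=0,1,3$ it is this product.

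Write $\theta_j\subset \pi^S_{2^{j+1}-2}$ for the set of elements of Kervaire invariant one. By Browder \cite{Browder}, $\MK^{4k+2}$ is smoothable exactly when $k=2^j-1$ and $\theta_{j+1}$ is non-empty. Hill, Hopkins and Ravenel \cite{HHR} proved that $\theta_j$ is empty for $j\geq 7$, and Lin, Wang and Xu \cite{LWX} settled the last case by showing that $\theta_6$ is non-empty. Thus the smoothable Kervaire manifolds are those of dimension $2$, $6$, $14$, $30$, $62$ and $126$.

Free actions on these manifolds were studied by Crowley and Hambleton \cite{CH}. They showed that the same groups of odd order act freely on $\MK^{4k+2}$ as on $S^{2k+1}\times S^{2k+1}$, and they observed that a theorem of Brumfiel, Madsen and Milgram \cite{BMM} excludes free involutions unless $k=2^j-1$. For $k=2^j-1$ they constructed a smooth free involution when $\theta_{j+1}$ is non-empty, and a PL one when $\theta_j$ contains an element of order two. This covers the dimensions up to $126$. Dimension $254$ would follow from an element of order two in $\theta_6$, which to our knowledge has not been found (compare \cite{May}). From dimension $510$ onwards both hypotheses are false. They asked the following.

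\begin{question}[{\cite[Question 1.3]{CH}}]\label{q:CH}
Is there a free, orientation-preserving PL involution on $\MK^{4k+2}$ when $4k+2=2^{j+2}-2\geq 254$?
\end{question}

Our main result shows that no hypothesis on the sets $\theta_j$ is needed.

\begin{thma}
For $k\geq 0$, the following are equivalent.
\begin{enumerate}
\item $\MK^{4k+2}$ admits a free, orientation-preserving PL involution.
\item $\MK^{4k+2}$ admits a free topological involution.
\item $k=2^j-1$ for some $j\geq 0$.
\end{enumerate}
\end{thma}

The new implication is (iii) $\Rightarrow$ (i). It answers Question \ref{q:CH} in every dimension.

\begin{corollary}
Each of the non-smoothable manifolds $\MK^{254}$, $\MK^{510}$, $\MK^{1022},\dots$ admits a free, orientation-preserving PL involution.
\end{corollary}

The construction changes an orbit space only near an embedded projective space, so it also applies to larger groups. The next result covers all groups of twice odd order with no non-abelian dihedral subgroup.

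\begin{thmb}
Let $\pi$ be a finite group of odd order. For $k\geq 0$, the following are equivalent.
\begin{enumerate}
\item $\bZ/2\times\pi$ acts freely on $\MK^{4k+2}$ by orientation-preserving PL homeomorphisms.
\item $\bZ/2\times\pi$ acts freely on $\MK^{4k+2}$ by homeomorphisms.
\item $k=2^j-1$ for some $j\geq 0$, and $\pi$ is abelian of rank at most two.
\end{enumerate}
\end{thmb}

We do not settle the following problems. The first is the other half of \cite[Question 1.3]{CH}.

\begin{question}
Can $\bZ/2\times\bZ/2$ act freely on a Kervaire manifold of dimension greater than $30$? For which $j$ does $\bZ/4$, or a given dihedral group, act freely on $\MK^{2^{j+2}-2}$?
\end{question}

Here is an outline of the proof of Theorem A. Put $l=2k+1$. The orbit space of a free, orientation-preserving PL involution is a union of two disc bundles over $\bR P^l$ \cite[Theorem 3.9]{CH}. Crowley and Hambleton build examples by altering the gluing map on one small disc, using a class $\alpha\in\pi_{2l-1}(S^l)$. In the double cover this alteration occurs twice, so $2\alpha$ has to be the Whitehead square $\Wh$. It is this equation which ties their method to $\theta_j$.

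We make the alteration along a projective space $\bR P^t$ instead of at a point. Its preimage in the double cover is a sphere, which lies in a single disc, and so the effect upstairs is still measured by an element of $\pi_{2l-1}(S^l)$. We show that this element is $\Wh$ if the alteration comes from a stable map, out of a stunted projective space, which is detected by $Sq^{l+1}$. The stunted projective space depends on the disc bundle. For a bundle which is stably the negative of twice the Hopf line bundle, Mahowald's work \cite{Mahowald} supplies the required map whenever $l+1\geq 16$ is a power of two.

The idea that Mahowald's construction can stand in for the missing elements of $\theta_j$, once framings are twisted in codimension two, is due to Cohen, Jones and Mahowald \cite{CJM}. They obtained codimension two immersions with non-zero Kervaire invariant in all the dimensions $2^{j+1}-2$. From \cite{CH} we take the decomposition into two pieces, the recognition of $\MK^{4k+2}$ by its attaching map, and the use of \cite{BMM} to control the PL obstructions.

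The stable map is described in Section \ref{sec:stable} and desuspended in Section \ref{sec:whitehead}. In Section \ref{sec:reglue} we use it to build a Poincar\'e pair, which is shown in Section \ref{sec:spivak} to be homotopy equivalent to a PL manifold. Theorems A and B are proved in Sections \ref{sec:thma} and \ref{sec:thmb}.

\section{Stunted projective spaces and Mahowald's construction}\label{sec:stable}

In Sections \ref{sec:stable}--\ref{sec:spivak} we assume that $N=2k+2$ is a power of two with $N\geq 16$, and we put
\[ l=N-1,\qquad c=N/8,\qquad t=c-2 .\]
We write $P^i=\bR P^i$, with Hopf line bundle $\lambda$ and $x=w_1(\lambda)$. Homology and cohomology have $\bZ/2$ coefficients unless others are shown.

Let $Y$ be a $0$-connected spectrum and let $\psi\colon Y\to S^0$ be a stable map with mapping cone $C_\psi$. Applying $Sq^N$ to the generator of $H^0(C_\psi)$ gives a class
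\[ Sq^N(\psi)\in H^N(C_\psi)\cong H^{N-1}(Y). \]
This class is natural in $Y$, and hence additive in $\psi$. It vanishes when $Y=S^{N-1}$, by Adams \cite{Adams}.

\begin{proposition}\label{prop:stable}
Let $Y$ be the Thom spectrum of the virtual bundle $(N+1)-(c+1)\lambda$ over $P^{c-1}$, which has one cell in each dimension from $N-c$ to $N-1$. There is a stable map $\psi\colon Y\to S^0$ with $Sq^N(\psi)\neq 0$.
\end{proposition}

We claim no originality for this statement (compare \cite{CJM,HK}), but we derive it from two standard results. Let $\mathcal A$ be the Steenrod algebra. Let $B(m)$ be the Brown--Gitler spectrum with
\[ H^*(B(m))=\mathcal A/\mathcal A\{\chi(Sq^i): i>m\}, \]
and let $u\in H^0(B(m))$ be the generator.

\begin{theorem}[Brown--Gitler \cite{BG}]\label{thm:BG}
For every CW complex $K$ and every $q\leq 2m+1$, the map $B(m)_q(K)\to H_q(K)$ induced by $u$ is surjective.
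\end{theorem}

\begin{theorem}[Mahowald \cite{Mahowald}, Brown--Peterson \cite{BP}]\label{thm:Mahowald}
The spectrum $\Sigma^{N-c}B(c/2)$ has $H^{N-1}\cong\bZ/2$, and there is a $2$-local stable map $\psi_0\colon\Sigma^{N-c}B(c/2)\to S^0$ with $Sq^N(\psi_0)\neq 0$.
\end{theorem}

Mahowald defines $\psi_0$ on the $c$-th Snaith summand of $\Omega^2S^9$, using the $J$-homomorphism and a double loop map $\Omega^2S^9\to SO$ which extends a generator of $\pi_7(SO)$. Brown and Peterson identify this summand with $\Sigma^{N-c}B(c/2)$ at the prime $2$. See also \cite{HK}.

\begin{proof}[The proof of Proposition \ref{prop:stable}]
Let $\nu=(c+1)-(c+1)\lambda$ be the stable normal bundle of $P^c$, of virtual rank zero. By Theorem \ref{thm:BG} the mod $2$ fundamental class of $P^c$ lifts to $B(c/2)_c(P^c)$. Under Atiyah duality a lift becomes a stable map
\[ b\colon T(\nu)\to B(c/2) \]
such that $b^*u$ is the Thom class $u_\nu$. Since $c$ is a power of two,
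\[ w(\nu)=(1+x)^{-c-1}=(1+x)^{c-1}\in H^*(P^c), \]
and so $b^*(Sq^{c-1}u)=x^{c-1}u_\nu$. This class remains non-zero over $P^{c-1}$. Restricting $b$ to $P^{c-1}$ and suspending $N-c$ times therefore gives a map $Y\to\Sigma^{N-c}B(c/2)$ which is an isomorphism on $H^{N-1}$. Its composite with $\psi_0$ has non-zero $Sq^N$. As $Y$ is finite, an odd multiple of this $2$-local map is defined integrally.
\end{proof}

\section{Sphere bundles and the Whitehead square}\label{sec:whitehead}

Regard $S^l$ as the unit sphere of $\bC^{N/2}$. Let $\omega$ be the real vector bundle of rank $N-2$ over $P^l$ whose fibre at $[v]$ is the Hermitian complement of $\bC v$. Let $\tau$ be the tangent bundle of $P^l$. Then $\omega\oplus 2\lambda\cong\bR^N$ and $\tau\oplus\bR\cong N\lambda$. We put
\[ \mu=(l-t)\lambda\oplus\omega,\qquad d=\operatorname{rank}\mu=2l-1-t. \]
As virtual bundles,
\[ \mu-\tau=(N+1)-(c+1)\lambda. \]
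Hence the spectrum $Y$ of Proposition \ref{prop:stable} is the Thom spectrum of $\mu-\tau$ over $P^{t+1}$.

We write $S^\mu$ for the fibrewise one-point compactification of $\mu$, and $T(\mu)$ for the Thom space. Fibrewise maps are required to preserve the section at infinity.

\begin{definition}\label{def:gamma}
Let $g\colon S^\mu\to S^\tau$ be a fibrewise map over $P^t$. A hemisphere $D^{t+1}\subset S^{t+1}$ gives the characteristic map of the top cell of $P^{t+1}$. Trivialize $\mu$ and $\tau$ over this disc. Then $g$ determines a map $\bar g\colon S^t_+\wedge S^d\to S^l$. The space $D^{t+1}_+\wedge S^d$ is obtained from $S^t_+\wedge S^d$ by attaching one cell along the collapse map
\[ \delta\colon S^{2l-1}=\bd(D^{t+1}\times D^d)\longrightarrow (S^t\times D^d)/(S^t\times S^{d-1})=S^t_+\wedge S^d .\]
We define $\gamma(g)=\bar g\circ\delta\in\pi_{2l-1}(S^l)$.
\end{definition}

Thus $g$ extends over $P^{t+1}$ if and only if $\gamma(g)=0$. Note also that $\delta$ is the Pontryagin--Thom collapse of the standard framed sphere $S^t\subset S^{2l-1}$.

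\begin{proposition}\label{prop:whitehead}
There is a fibrewise map $g\colon S^\mu\to S^\tau$ over $P^t$ with $\gamma(g)=\Wh$.
\end{proposition}

\begin{proof}
Work over $P=P^{t+1}$, and choose $\tau^\perp$ with $\tau\oplus\tau^\perp=\bR^q$, where $q$ is large. The map $\psi$ of Proposition \ref{prop:stable} is represented by a map $T(\mu\oplus\tau^\perp)\to S^q$. Equivalently, it is a fibrewise map
\[ \psi\colon S^{\mu\oplus\tau^\perp}\to S^{\tau\oplus\tau^\perp}=P\times S^q .\]
By the Freudenthal theorem, the suspension map $\Omega^dS^l\to\Omega^{d+q-l}S^q$ is $t$-connected, since $d+t=2l-1$. After a homotopy we may therefore assume that, over $P^t$, the map $\psi$ is the fibrewise suspension $g\wedge\id$ of a map $g\colon S^\mu\to S^\tau$. As $g\wedge\id$ extends over $P$, the class $\gamma(g)$ is stably trivial. The kernel of $\pi_{2l-1}(S^l)\to\pi^S_{l-1}$ is generated by $\Wh$, which has order two. So it is enough to show that $\gamma(g)\neq0$.

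Suppose that $\gamma(g)=0$. Let $g'$ be an extension of $g$ over $P$, and let $\psi'\colon Y\to S^0$ be the stable map represented by $g'\wedge\id$. The maps $\psi$ and $\psi'$ agree on the $(N-2)$-skeleton of $Y$, so their difference factors through the top cell $S^{N-1}$. By Adams' theorem,
\[ Sq^N(\psi')=Sq^N(\psi)\neq 0. \]

To obtain a contradiction, let $C_1$ and $C_2$ be the mapping cones of the maps
\[ T(\mu)\to T(\tau)\qquad\text{and}\qquad T(\mu\oplus\tau^\perp)\to T(\tau\oplus\tau^\perp)=P_+\wedge S^q \]
induced by $g'$. If $C$ is the fibrewise mapping cone of $g'$, then $C_1=C/P$ and $C_2=(C\wedge_PS^{\tau^\perp})/P$. Hence there is a Thom isomorphism
\[ \wt H^*(C_1)\cong\wt H^{*+q-l}(C_2). \]
It commutes with Steenrod squares, because $w(\tau^\perp)=(1+x)^{-N}=1$ in $H^*(P)$. Now $C_1$ is a space and $N>l$, so $Sq^N$ vanishes on $H^l(C_1)$. Therefore $Sq^N$ vanishes on $H^q(C_2)$.

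The projection $P_+\wedge S^q\to S^q$ induces a map $C_2\to\Sigma^qC_{\psi'}$ which covers the identity of $\Sigma T(\mu\oplus\tau^\perp)$. This map is injective on $H^{q+N}$, since $H^{q+N-1}(P_+\wedge S^q)=0$. It follows that $Sq^N(\psi')=0$, which is the desired contradiction.
\end{proof}

\begin{remark}
If we take $t=0$ in Definition \ref{def:gamma}, then $g$ is an element $\alpha\in\pi_{2l-1}(S^l)$ and $\gamma(g)=\pm2\alpha$. In this case the construction of the next section reduces to the pinch map of \cite[Definition 4.6]{CH}.
\end{remark}

\section{Regluing and the Kervaire manifold}\label{sec:reglue}

Let $\xi=\omega\oplus\bR$, an oriented bundle of rank $l$ over $P^l$. Put
\[ W=D(\xi),\qquad V=\bd W=S(\xi), \]
with projection $p\colon V\to P^l$. The summand $\bR$ provides two disjoint sections $s_\pm\colon P^l\to V$. Both $W$ and $V$ have fundamental group $\bZ/2$. Tildes will denote universal covers and lifts to them.

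The double of $W$ is $S(\omega\oplus\bC)$. It is the quotient of
\[ A=\{(v,y,z)\in S^l\times\bC^{N/2}\times\bC \;:\; y\perp\bC v,\ |y|^2+|z|^2=1\} \]
by the involution $(v,y,z)\mapsto(-v,y,z)$. The map $(v,y,z)\mapsto(v,y+zv)$ identifies $A$ with $S^l\times S^l$. Under this identification, the zero section of the half $\wt W=\{\operatorname{Re}z\geq0\}$ is the diagonal.

We now use the map $g$ of Proposition \ref{prop:whitehead} to alter $p$. The normal bundle of $s_+(P^t)$ in $V$ is $\mu|_{P^t}$. Let $U=D(\mu|_{P^t})$ be a thin tubular neighbourhood, disjoint from $s_-(P^l)$. Deform $p$ to a map $p'$ which agrees on $U$ with the projection $U\to P^t\subset P^l$.

Stereographic projection identifies $S^\tau$ with $(S^l\times S^l)/\pm1$, fibred over the first coordinate, with the diagonal as section at infinity. The second coordinate defines a map $\pr_2\colon S^\tau\to P^l$, which is the identity on the section at infinity.

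\begin{definition}\label{def:f}
Let $f\colon V\to P^l$ be equal to $p'$ outside $U$, and equal on $U$ to the composite
\[ D(\mu|_{P^t})\longrightarrow S^\mu\xrightarrow{\ g\ }S^\tau\xrightarrow{\ \pr_2\ }P^l, \]
where the first map collapses the boundary of each fibre. Let $Z$ be the mapping cylinder of $f$, so that $V\subset Z\simeq P^l$.
\end{definition}

The two formulas for $f$ agree on $\bd U$. Since $f\circ s_-\simeq\id$, the inclusion $V\subset Z$ is an isomorphism on fundamental groups. The purpose of this section is to prove the following result.

\begin{theorem}\label{thm:reglue}
The pair $(Z,V)$ is a finite oriented Poincar\'e pair of dimension $2l$. Moreover, suppose that $S^l\times S^l$ contains an odd number of disjoint copies of $\wt W$, whose zero sections are each homotopic, up to sign, to the diagonal. Replacing every copy by $\wt Z$, glued along $\wt V$, gives a space homotopy equivalent to $\MK^{2l}$.
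\end{theorem}

\begin{lemma}\label{lem:lift}
The lift $\wt f\colon\wt V\to S^l$ is homotopic to the composite
\[ \wt V\longrightarrow\wt V\vee S^{2l-1}\xrightarrow{\ \wt p\,\vee\,\Wh\ }S^l, \]
where the first map pinches off a disc.
\end{lemma}

\begin{proof}
The preimage $\wt U$ of $U$ is a tubular neighbourhood of the sphere $\wt s_+(S^t)$, and this sphere bounds the embedded disc $\Delta=\wt s_+(D^{t+1})$. As $U$ is thin, $\wt U$ lies in the interior of a $(2l-1)$-disc $D\subset\wt V$ which is a neighbourhood of $\Delta$.

Write $\mu=\lambda\oplus\mu'$ with $\mu'=(l-t-1)\lambda\oplus\omega$. Over $D^{t+1}$ the bundle $\mu'$ is the normal bundle of $\Delta$. Along $S^t$ the summand $\lambda$ is the direction normal to $S^t$ in $D^{t+1}$. So the trivialization of $\mu$ over $D^{t+1}$ gives $S^t\subset D$ its standard framing, and the collapse map
\[ D/\bd D\to\wt U/\bd\wt U=S^t_+\wedge S^d \]
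is $\pm\delta$.

Regard $(\wt p',\wt f)$ as a section of the pullback of $S^\tau$ to $\wt V$. Outside $\wt U$ it is the section at infinity. Hence $\wt f$ and $\wt p'$ agree outside $D$, and their difference element is the map $D/\bd D\to S^l$ obtained by trivializing this sphere bundle over $D$. Since $\pi_{t+1}(S^l)=0$, any two discs in $S^l$ spanning $S^t$ are homotopic relative to $S^t$. Over $S^t$ the trivialization is therefore homotopic to the one used to define $\bar g$. Thus the difference element is $\bar g\circ\delta=\Wh$. Choices of orientation do not matter, because $\Wh$ has order two and is fixed by maps of degree $-1$. Finally, $\wt p'\simeq\wt p$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:reglue}]
Let $h\colon\wt V\to\wt V\vee S^{2l-1}\to\wt V$ be the pinch map on the class $\wt s_+\circ\Wh$. It induces the identity on integral homology, so it is a homotopy equivalence. By Lemma \ref{lem:lift}, $\wt f\simeq\wt p\circ h$. Since $\wt W$ is the mapping cylinder of $\wt p$, the pairs $(\wt Z,\wt V)$ and $(\wt W,\wt V)$ are homotopy equivalent.

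Let $[Z]\in H_{2l}(Z,V;\bZ)\cong H_{2l-1}(V;\bZ)$ correspond to $[V]$. Its transfer is a fundamental class of $(\wt Z,\wt V)$. Cap product with $[Z]$, with coefficients in $\bZ[\bZ/2]$, is identified with cap product with this transfer in the double cover. So $(Z,V)$ is an oriented Poincar\'e pair, and it is finite by construction.

For the second statement, Lemma \ref{lem:lift} allows us to replace $\wt f$ by a map which agrees with $\wt p$ outside a disc $D$ and has difference element $\Wh$. The two mapping cylinders are then formed from a common subspace by attaching the cell $D\times I$. The attaching maps differ by $[\sigma,\sigma]$, where $\sigma$ is the zero section. Up to homotopy, then, our operation removes an odd number $m$ of open discs from $S^l\times S^l$, and reattaches each of them with $[\sigma,\sigma]$ added to its attaching map.

The complement of the discs is homotopy equivalent to
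\[ S^l\vee S^l\vee S^{2l-1}_2\vee\dots\vee S^{2l-1}_m. \]
Let $a_1,a_2,b_2,\dots,b_m$ be the inclusions of the summands, so that $\sigma=\pm(a_1+a_2)$. The discs were originally attached by $[a_1,a_2]-\sum b_i$ and by $b_2,\dots,b_m$. After the change, the $i$-th cell cancels $S_i^{2l-1}$ and identifies $b_i$ with $-[\sigma,\sigma]$, for each $i\geq2$. What remains is $(S^l\vee S^l)\cup_\varphi e^{2l}$ with
\[ \varphi=[a_1,a_2]+m[\sigma,\sigma]=[a_1,a_2]+[a_1,a_1]+[a_2,a_2]. \]
The last equality uses $[a_2,a_1]=-[a_1,a_2]$ and $2[a_i,a_i]=0$, which hold because $l$ is odd. By \cite[Lemma 5.2]{CH}, this is the attaching map of the top cell of $\MK^{2l}$.
\end{proof}

\section{The Spivak normal fibration and surgery}\label{sec:spivak}

We next replace $Z$ by a manifold without changing its boundary.

\begin{theorem}\label{thm:manifold}
There is a compact oriented PL manifold $E$ with $\bd E=V$, and a homotopy equivalence $E\to Z$ which is the identity on $V$.
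\end{theorem}

The main step is to find a PL reduction of the Spivak normal fibration. We need two results. The first is \cite[Corollary 3.4]{BMM}, in the form used in \cite[Theorem 8.7]{CH}. The classes with $\bZ_{(2)}$ coefficients are treated in \cite{MM1}.

\begin{theorem}[Brumfiel--Madsen--Milgram]\label{thm:BMM}
There are classes
\[ K_{4i}\in H^{4i}(G/TOP;\bZ_{(2)}),\qquad K_{4i-2}\in H^{4i-2}(G/TOP;\bZ/2),\qquad i\geq1, \]
which define a $2$-local equivalence from $G/TOP$ to a product of Eilenberg--MacLane spaces, and which have the following property. The image of $K_a$ in $H^a(SG;\bZ/2)$ is zero unless $a$ or $a+2$ is a power of two.
\end{theorem}

\begin{theorem}[Brumfiel \cite{Brumfiel}]\label{thm:Brumfiel}
For $i\geq2$, the subgroup $bP_{4i}$ is a direct summand of the group $\Theta_{4i-1}$ of homotopy spheres.
\end{theorem}

\begin{lemma}\label{lem:reduction}
Let $Q$ be a finite simply connected complex whose reduced integral homology is $\bZ/2$ in the degrees $N,N+2,\dots,2N-4$, is $\bZ$ in degree $2N-2$, and is zero otherwise. Then every composite $Q\to BSG\to B(G/PL)$ is null-homotopic.
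\end{lemma}

\begin{proof}
Up to homotopy, $Q$ is $(N-1)$-connected of dimension $2N-2$. So $Q\simeq\Sigma Q'$ for a finite $(N-2)$-connected complex $Q'$. We must show that any composite $\phi\colon Q'\to SG\to G/PL$ is null-homotopic.

Since $TOP/PL=K(\bZ/2,3)$, we have $[Q',G/PL]=[Q',G/TOP]$. The homotopy groups of $G/TOP$ lie in even degrees. For even $a>0$, the groups $H^a(Q';\bZ)$ and $H^a(Q';\bZ/2)$ vanish unless $N\leq a\leq 2N-4$. In that range both are $\bZ/2$, and reduction mod $2$ is an isomorphism. Thus $[Q',G/TOP]$ is a finite $2$-group, and $\phi$ is determined by the mod $2$ classes $\phi^*K_a$ for even $a$ with $N\leq a\leq2N-4$. By Theorem \ref{thm:BMM}, all of these vanish except perhaps $\phi^*K_N$.

Let $R=S^{N-1}\cup_2e^N$. Choose a map $R\to Q'$ which is an isomorphism on $H_{N-1}(-;\bZ)$, and hence on $H^N(-;\bZ)$. It suffices to show that $\phi|_R$ is null-homotopic. As $\pi_{N-1}(G/PL)=0$, we have
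\[ [R,G/PL]=\pi_N(G/PL)/2\cong\bZ/2. \]
Similarly, $\pi_N(B(PL/O))/2=\Theta_{N-1}/2$ injects into $[R,B(PL/O)]$. The image of $\pi_N(G/PL)\to\Theta_{N-1}$ is $bP_N$, which has even order and is a direct summand by Theorem \ref{thm:Brumfiel}. Therefore
\[ [R,G/PL]\to[R,B(PL/O)] \]
is injective. But $\phi$ factors through $G/O$, which is the homotopy fibre of $G/PL\to B(PL/O)$. Hence $\phi|_R$ is null-homotopic.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:manifold}]
Let $X=W\cup_VZ$. By Theorem \ref{thm:reglue}, $X$ is an oriented Poincar\'e complex with $\pi_1(X)=\bZ/2$ and $\wt X\simeq\MK^{2l}$.

Fix a degree one spherical class in the Thom space of the Spivak fibration $\nu_X$. It restricts to such classes for the pairs $(W,V)$ and $(Z,V)$. By uniqueness \cite[Theorem 3.5]{WallPC}, there is a stable fibre homotopy equivalence $\nu_X|_W\simeq\nu_W$ carrying the first of these to the Pontryagin--Thom collapse of $W$. Stably $\nu_W=-\tau-\xi=(2-N)\lambda$. So $\nu_W$ is the restriction of the stable vector bundle $\beta=(2-N)\lambda_X$, where $\lambda_X$ is the non-trivial line bundle over $X$. The resulting trivialization of $\nu_X-\beta$ over $W$ gives a map
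\[ \zeta\colon X/W\to BSG \]
whose pullback to $X$ classifies $\nu_X-\beta$.

The space $X/W=Z/V$ is simply connected. By Poincar\'e duality,
\[ \wt H_i(X/W;\bZ)\cong H^{2l-i}(P^l;\bZ). \]
This group is $\bZ$ for $i=l$ and $i=2l$, is $\bZ/2$ for even $i$ with $l<i<2l$, and is zero otherwise. In particular $\pi_l(X/W)\cong\bZ$.

The pair $(X,W)$ is $(l-1)$-connected, since $(\wt Z,\wt V)\simeq(\wt W,\wt V)$. Also $\pi_{l-1}(W)=0$. By the relative Hurewicz theorem, a generator of $\pi_l(X/W)$ is therefore represented by a map $S^l\to X$. This map lifts to $\wt X$, so it pulls $\beta$ back to a trivial bundle. It also pulls $\nu_X$ back trivially, because $\wt X\simeq\MK^{2l}$ and the Kervaire manifold is parallelizable away from a point.

Hence $\zeta$ extends over the complex $Q=(X/W)\cup e^{l+1}$ obtained by killing the generator. This complex satisfies the hypotheses of Lemma \ref{lem:reduction}. We conclude that $X/W\to BSG\to B(G/PL)$ is null-homotopic. Thus $\nu_X$ has a PL reduction which extends the given one over $W$.

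Restricting to $Z$ and applying transversality, we obtain a degree one PL normal map $(E',V)\to(Z,V)$ which is the identity on $V$. Its surgery obstruction lies in $L_{2l}(\bZ[\bZ/2],+)$. Since $2l\equiv2\pmod4$, the map
\[ \bZ/2\cong L_{2l}(\bZ)\to L_{2l}(\bZ[\bZ/2],+) \]
is an isomorphism \cite[\S13A]{WallBook}. If the obstruction is non-zero, we cancel it by connected sum, in the interior, with the normal map $\MK^{2l}\to S^{2l}$ of Kervaire invariant one. Surgery relative to $V$ now produces $E$.
\end{proof}

\section{The proof of Theorem A}\label{sec:thma}

We use one further fact from simply connected surgery.

\begin{lemma}[{\cite[Lemma 8.4]{CH}}]\label{lem:rigid}
For $k\geq1$, a closed PL manifold homotopy equivalent to $\MK^{4k+2}$ is PL homeomorphic to it.
\end{lemma}

\begin{proof}[The proof of Theorem A]
Clearly (i) implies (ii). If $\MK^{4k+2}$ has a free involution, then it bounds the mapping cylinder of the quotient map. By \cite[Theorem 1.3]{BMM}, it is a topological boundary only if $k=2^j-1$. So (ii) implies (iii), as noted in \cite{CH}.

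Now assume that $N=2k+2$ is a power of two. If $N\leq8$, then $\MK^{4k+2}$ is a product of two odd-dimensional spheres, and we use the antipodal map on one factor. If $N\geq16$, let $E$ be given by Theorem \ref{thm:manifold} and put
\[ M=W\cup_VE. \]
This is a closed oriented PL manifold with fundamental group $\bZ/2$. Its universal cover is obtained from $A\cong S^l\times S^l$ by replacing one copy of $\wt W$ by $\wt E$, and $\wt E$ is homotopy equivalent to $\wt Z$ relative to $\wt V$. By Theorem \ref{thm:reglue} and Lemma \ref{lem:rigid}, $\wt M$ is PL homeomorphic to $\MK^{4k+2}$. The deck transformation is the required involution.
\end{proof}

\begin{remark}
In the terminology of \cite{CH}, these involutions have linear type. Their characteristic bundle is the vector bundle $\xi$, which is stably $-2\lambda$.
\end{remark}

\section{The proof of Theorem B}\label{sec:thmb}

We first consider existence, with $N\geq16$ a power of two. The torus $S^1\times S^1$ acts freely on $A$ by
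\[ (\alpha_1,\alpha_2)\cdot(v,y,z)=(\alpha_1v,\alpha_2y,\alpha_2z). \]
Let $\pi$ be an abelian group of odd order and rank at most two. Embed $\pi$ in the torus, and let $\Gamma\cong\bZ/2\times\pi$ be generated by $\pi$ and $(-1,1)$. Then $\pi$ acts freely on $A'=A/\langle(-1,1)\rangle=W\cup_VW$. Let $P\cong P^l$ be the zero section of the first copy of $W$.

\begin{lemma}\label{lem:embed}
The immersion $P\subset A'\to A/\Gamma$ is regularly homotopic to an embedding.
\end{lemma}

\begin{proof}
After a small isotopy of $P$ in $A'$, the immersion has only transverse double points. Since $\pi$ has odd order, these correspond bijectively to the points of $P\cap hP$, where $h$ runs through representatives of the pairs $\{h,h^{-1}\}$ of non-trivial elements of $\pi$.

Each $h$ is isotopic to the identity of $A'$, and $l$ is odd. So the intersection number $P\cdot hP=P\cdot P$ is zero, and the points of $P\cap hP$ can be arranged in pairs of opposite sign. Join the two points of a pair by an arc in $P$ and an arc in $hP$. Because $\pi_1(P)\to\pi_1(A')$ is onto, we may choose the arcs so that their union is null-homotopic. Their image in $A/\Gamma$ is then a Whitney circle for the two double points. As $l\geq3$, the Whitney trick removes this pair by a regular homotopy and creates no new double points. Repeating the process gives an embedding.
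\end{proof}

For the converse we use a theorem of Lewis \cite[Theorem A]{Lewis}, as in \cite[\S1]{CH}. It says that if $l$ is odd and $p$ is an odd prime not dividing $l+1$, then a $p$-group acting freely on a closed manifold with the integral cohomology ring of $S^l\times S^l$ is abelian. The rest of the argument is standard.

\begin{lemma}\label{lem:odd}
Let $N=l+1\geq2$ be a power of two. If a group $\pi$ of odd order acts freely on $\MK^{2l}$, then $\pi$ is abelian of rank at most two.
\end{lemma}

\begin{proof}
Each non-trivial element acts on $H^l(\MK^{2l};\bZ)$ by a matrix of finite order in $SL_2(\bZ)$. Its Lefschetz number is zero, so the matrix has trace $2$ and is the identity.

Fix an odd prime $p$ dividing $|\pi|$, and use $\bF_p$ coefficients. Let $S$ be a Sylow $p$-subgroup, which is abelian by Lewis' theorem, and let $\Omega\subset S$ be the subgroup of elements of order dividing $p$. In the spectral sequence of the Borel construction, a basis $u_1,u_2$ of $H^l(\MK^{2l})$ transgresses to classes $\kappa_1,\kappa_2\in H^N(\pi)$. Restricting to $\Omega$ and factoring out nilpotent elements gives polynomial functions $f_1,f_2$ of degree $N/2$ on $\Omega\otimes\overline\bF_p$. They are invariant under the normalizer of $S$.

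The $f_i$ are not both zero. Otherwise the spectral sequence for a subgroup of order $p$ would collapse, whereas its orbit space has finite-dimensional cohomology. So one of the $\kappa_i$ is not a zero divisor in $H^*(\Omega)$. In the spectral sequence for $\Omega$, the differential $d_N(u_1u_2)=\kappa_1u_2-\kappa_2u_1$ is therefore injective on the top row. It follows that $H^*(\Omega)/(\kappa_1,\kappa_2)$ injects into the finite-dimensional space $H^*(\MK^{2l}/\Omega)$. Hence $f_1$ and $f_2$ have no common zero other than the origin. In particular $\Omega$ has rank at most two.

Let $\varepsilon$ be an eigenvalue of an element of the normalizer acting on $\Omega\otimes\overline\bF_p$. Some $f_i$ is non-zero on an eigenvector, so $\varepsilon^{N/2}=1$. As $\varepsilon$ has odd order, $\varepsilon=1$. The quotient of the normalizer of $S$ by its centralizer has order prime to $p$, so it acts faithfully and semisimply on $\Omega$. It is therefore trivial. By Burnside's theorem $\pi$ has a normal $p$-complement. This holds for every $p$, so $\pi$ is the product of its Sylow subgroups.
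\end{proof}

\begin{proof}[The proof of Theorem B]
Clearly (i) implies (ii), and (ii) implies (iii) by Theorem A and Lemma \ref{lem:odd}. Assume (iii). If $N=2k+2\leq8$, then $\MK^{4k+2}$ is a product of odd-dimensional spheres, on which $S^1\times S^1$ acts freely. So let $N\geq16$.

Regular homotopy preserves normal bundles. Hence Lemma \ref{lem:embed} provides an embedding $W\subset A/\Gamma$ under which $\pi_1(W)$ maps isomorphically to $\bZ/2\subset\Gamma$. The preimage of $W$ in $A\cong S^l\times S^l$ consists of $|\pi|$ disjoint copies of $\wt W$. Their zero sections are homotopic to the diagonal, because $\Gamma$ lies in a connected group acting on $A$. Put
\[ M=(A/\Gamma-\inn W)\cup_VE. \]
Since $\pi_1(V)\cong\pi_1(E)$, the closed oriented PL manifold $M$ has a regular $\Gamma$-covering which is obtained from $A$ by replacing each copy of $\wt W$ by $\wt E$. The number $|\pi|$ of copies is odd. By Theorems \ref{thm:reglue} and \ref{thm:manifold} and Lemma \ref{lem:rigid}, this covering space is PL homeomorphic to $\MK^{4k+2}$. The deck transformations give the action required in (i).
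\end{proof}

\end{document}
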